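# Log-Sobolev inequality for the Kawasaki dynamics of the Ising model up to and at criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the log-Sobolev constant of a ferromagnetic Ising model conditioned on its magnetization in terms of the susceptibility of the unconditioned model. As a consequence, the Kawasaki dynamics mixes in polynomial time at the critical temperature of $\mathbb Z^d$ for $d\ge5$, and at the tree uniqueness threshold on every connected graph. The proof couples the reverse heat flow transport maps for all values of the chemical potential, and lets the noise select the value at which the constraint holds.

## 1 Introduction

This paper shows that the conservative dynamics of the Ising model slows down at most polynomially at a critical point with a mean-field susceptibility bound. The estimate is uniform in the magnetization and in the boundary condition. We begin by describing the model.

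Let $J$ be a symmetric $n\times n$ matrix with non-negative entries and zero diagonal, and let $h\in\mathbb R^n$. For a chemical potential $\theta\in\mathbb R$, the *grand canonical* measure on $\{\pm1\}^n$ is
$$\mu_\theta(\sigma)\propto\exp\Bigl(\frac12\langle\sigma,J\sigma\rangle+\langle h+\theta\mathbf 1,\sigma\rangle\Bigr).$$
We identify $\sigma$ with its set $S$ of plus spins. For $1\le k\le n-1$, the *canonical* measure is
$$\mu^k:=\mu_\theta\bigl(\,\cdot\bigm| |S|=k\bigr),$$
and it does not depend on $\theta$.

Let $S^{ij}$ be the configuration obtained by exchanging the spins at $i$ and $j$. The Kawasaki dynamics accepts a proposed exchange with probability $\mu^k(S^{ij})/(\mu^k(S)+\mu^k(S^{ij}))$. We consider two standard versions, both in continuous time.

- The *global* dynamics proposes, at rate one, a uniformly random pair $i\in S$, $j\notin S$.
- The *local* dynamics on a connected graph $G=([n],E)$ proposes each edge at rate one.

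Both are reversible for $\mu^k$. We write $t_{\rm glob}$ and $t_{\rm loc}$ for their worst-case total variation mixing times.

With $\nabla_{ij}f(S):=f(S^{ij})-f(S)$, set
$$\mathcal D(f):=\frac1n\,\mathbb E_{\mu^k}\sum_{i\in S,\;j\notin S}(\nabla_{ij}f)^2 .$$
Let $C_{\rm PI}(\mu^k)$ and $C_{\rm LSI}(\mu^k)$ be the best constants in
$$\operatorname{var}_{\mu^k}f\le C_{\rm PI}\,\mathcal D(f),\qquad \operatorname{ent}_{\mu^k}f^2\le C_{\rm LSI}\,\mathcal D(f).$$
When $J=0$ and $h=0$, the first constant is of order one, and the second is of order
$$\ell_k:=\log\frac{n^2}{k(n-k)}$$
by a theorem of Lee and Yau [LY98]. Our question is how fast these constants can grow as the interaction approaches a phase transition.

**Prior work.** For the non-conservative Glauber dynamics, polynomial mixing at criticality is known in several settings. Lubetzky and Sly [LS12] proved it on $\mathbb Z^2$, and Bauerschmidt and Dagallier [BD24] on $\mathbb Z^d$ for $d\ge5$. For graphs of bounded degree at the tree uniqueness threshold, see [CCYZ25, CJMYZ26].

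For the Kawasaki dynamics, the results we know of stop short of the critical point.

- On $\mathbb Z^d$, diffusive bounds on the spectral gap and the log-Sobolev constant hold under strong spatial mixing [LuY93, Yau96, CM00, CMR02]. Ding, Song, and Sun [DSS23] established strong spatial mixing for all $\beta<\beta_c$. This property fails at $\beta_c$.
- On graphs of maximum degree $\Delta$, Carlson, Davies, Kolla, and Perkins [CDKP22] gave efficient algorithms strictly below the uniqueness threshold $\beta_u(\Delta)$. They also showed that the problem is computationally hard above $\beta_u$ at small magnetization. Kuchukova, Pappik, Perkins, and Yap [KPPY24] proved rapid mixing of the global dynamics for fixed $\beta<\beta_u$, using zero-freeness and local central limit theorems.
- Bauerschmidt, Bodineau, and Dagallier [BBD25] proved rapid mixing under a spectral condition on $J$. This goes beyond uniqueness on random regular graphs, but it reaches neither $\beta_c$ on the lattice nor $\beta_u$ on general graphs.

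We are not aware of an earlier polynomial bound for the Kawasaki dynamics at $\beta_c$ on any $\mathbb Z^d$, or at $\beta_u$ on general graphs. One obstacle is that conditioning on the magnetization destroys the correlation inequalities used in [BD24]. Another is that the Gaussian local limit theory behind the equivalence of ensembles is unavailable at a critical point.

**Our result and approach.** We prove the conservative counterpart of the theorem of [BD24], and with it polynomial mixing at both thresholds.

The starting point is the work of Chewi, Nitanda, and Zhang [CNZ24] on particle systems with a convex mean-field energy. They replace the energy by a self-consistent linear field and control the covariances of all tilts. The reverse heat flow of Kim and Milman [KM12] then gives a Lipschitz transport map from the Gaussian measure, which carries more information than a log-Sobolev inequality.

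A constraint on the magnetization is an extreme case of a convex mean-field energy, and its linear field is the chemical potential. We construct the transport maps for all chemical potentials from the same Gaussian vector and show that they are monotone in $\theta$. We then impose self-consistency separately for each realization of the noise. The argument needs no limit theorem and no correlation inequality for $\mu^k$.

**Notation.** We write $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_{\rm op}$ for the operator norm, and $\gamma$ for the standard Gaussian measure on $\mathbb R^n$. Let $\psi(y):=(1+e^{-2y})^{-1}$ and $\bar\psi:=1-\psi$. For $y\in\mathbb R^n$, let $\pi_y$ be the product measure under which $i\in S$ with probability $\psi(y_i)$. The constants implied by $\lesssim$ and $\asymp$ depend only on the number $M$ in Assumption 2.

## 2 Main result

We work under two assumptions.

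**Assumption 1 (Ferromagnetic interaction).** The matrix $J$ is symmetric, with non-negative entries and zero diagonal.

**Assumption 2 (Bounded local fields).** With $a:=\max_i\sum_jJ_{ij}$, we have $a+\|h\|_\infty\le M$.

For $t\in[0,1]$, let $\langle\cdot\rangle_t$ denote expectation for the unconditioned model with interaction $tJ$ and no external field. Define
$$\chi_t:=\max_i\sum_j\langle\sigma_i\sigma_j\rangle_t,\qquad \chi:=\max_{t\in[0,1]}\chi_t,\qquad \Lambda:=\exp\Bigl(a\int_0^1\chi_t\,dt\Bigr).$$
Note that $1\le\chi_t\le n$.

**Theorem 1 (Main result, general setting).** *Under Assumptions 1 and 2, for all $1\le k\le n-1$,*
$$C_{\rm PI}(\mu^k)\lesssim\chi^2\Lambda^4,\qquad C_{\rm LSI}(\mu^k)\lesssim\chi^2\Lambda^4\,\ell_k .$$
*Moreover, $t_{\rm glob}\lesssim\chi^2\Lambda^4\,n\log n$, and on any connected graph, $t_{\rm loc}\lesssim\chi^2\Lambda^4\,n^4\log^2n$.*

The next two theorems specialize this bound. In both, $J$ is $\beta$ times the adjacency matrix of the graph on which the local dynamics runs.

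**Theorem 2 (Main result, critical lattices).** *Let $d\ge5$ and $0\le\beta\le\beta_c(d)$. Consider the Ising model on a connected set of $n$ vertices of $\mathbb Z^d$, with zero bulk field and any boundary condition. Put $\delta:=\max\{1-\beta/\beta_c,\,1/n\}$. There is a constant $C$, depending only on $d$, such that for every $k$,*
$$C_{\rm LSI}(\mu^k)\le C\delta^{-C}\ell_k,\qquad t_{\rm glob}\le C\delta^{-C}n\log n,\qquad t_{\rm loc}\le C\delta^{-C}n^4\log^2n .$$
*In particular, both dynamics mix in polynomial time at $\beta=\beta_c$.*

**Theorem 3 (Main result, uniqueness threshold).** *Let $G$ be a connected graph on $n$ vertices with maximum degree at most $\Delta$, where $\Delta\ge3$. Let $h=0$ and $0\le\beta\le\beta_u:=\operatorname{artanh}\frac1{\Delta-1}$. Put $\delta:=\max\{1-\beta/\beta_u,\,1/n\}$. There is a universal constant $C$ such that for every $k$,*
$$C_{\rm LSI}(\mu^k)\le C\delta^{-16}\ell_k,\qquad t_{\rm glob}\le C\delta^{-16}n\log n,\qquad t_{\rm loc}\le C\delta^{-16}n^4\log^2n .$$

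Connectivity is used only for $t_{\rm loc}$. Theorem 3 therefore gives a polynomial-time sampler at $\beta=\beta_u$ for every graph and every magnetization. The threshold of [CDKP22] thus lies on the tractable side. The exponent does not depend on $\Delta$.

**Comparison with [BD24].** The bound of [BD24] for the Glauber dynamics is also exponential in the integrated susceptibility. Theorem 1 says that the conservation law costs only a fixed power of the same quantity, together with a factor $\chi^2$. For fixed $\delta$, the factor $\ell_k$ cannot be improved in general, by [LY98].

We also inherit the limitations of [BD24]. For $d=4$, the susceptibility bound of [AG83] has an extra logarithm, and Theorem 1 gives mixing times $\exp(O(\log^2n))$ at $\beta_c$. We do not obtain a polynomial bound at $\beta_c$ for $d=2,3,4$. The exponents above are not optimized. In particular, for fixed $\beta<\beta_c$, the cited lattice results give a better dependence on the volume for the local dynamics.

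## 3 Technical overview

### 3.1 Proof outline

Put $A:=J+aI$. This matrix is positive semidefinite, its entries are non-negative, and its row sums are at most $2a$. If $\sigma\sim\mu_\theta$ and $g\sim\gamma$ are independent, then, conditionally on
$$Y=h+\theta\mathbf 1+A\sigma+A^{1/2}g,$$
the spins have law $\pi_Y$. This is the Gaussian decomposition used in [BB19, BD24]. The reverse heat flow writes $Y$ as a function $Y(\theta,Z)$ of a single vector $Z\sim\gamma$. The Lipschitz constant in $Z$ is controlled by the covariances of the tilted measures; see [KM12, MS23, She24].

A direct adaptation of [CNZ24] would compare each tilt of $\mu^k$ with a grand canonical measure. It would then transfer a covariance bound through the Donsker–Varadhan principle. For a hard constraint, however, the relative entropy is $-\log\mu_\theta(|S|=k)$, which is unbounded in $n$. The heat flow exponentiates any loss in the covariance bound.

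We therefore reverse the order of the two steps. The heat flow is applied to the measures $\mu_\theta$, for which correlation inequalities are available, and the constraint is imposed afterwards. Let $L_1,\dots,L_n$ be independent of each other and of $Z$, with distribution function $\psi$. Then
$$S(\theta):=\{i:L_i\le Y_i(\theta,Z)\}$$
has law $\mu_\theta$ for each $\theta$. By the FKG inequality, the flow is monotone in $\theta$. Hence $S(\theta)$ grows one site at a time and passes through exactly one set $S^\star$ of size $k$.

Two facts complete the argument.

1. Every $\mu_\theta$ restricts to a multiple of $\mu^k$. The law of $S^\star$ therefore differs from $\mu^k$ only through the speed at which $S(\theta)$ grows, and we can bound this speed on both sides.
2. Resampling one $L_i$, or moving $Z$ infinitesimally, changes $S^\star$ by at most one exchange. The functional inequalities of the noise therefore transfer to $S^\star$ with the Kawasaki Dirichlet form.

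The second fact relies on the transport map being Lipschitz. Given $Z$, the set $S^\star$ is an order sample in the sense of Rosén [Ros97].

### 3.2 Auxiliary results

We use two sets of known facts about the Ising model.

**Lemma 4 ([FKG71], [DSS23]).** *For the Ising model with interaction $tJ$ and any external field in $\mathbb R^n$,*
$$0\le\operatorname{cov}(\sigma_i,\sigma_j)\le\langle\sigma_i\sigma_j\rangle_t\qquad\text{for all }i,j.$$
*In particular, the row sums and the operator norm of the covariance matrix are at most $\chi_t$.*

**Lemma 5 (Susceptibility bounds).**

1. *([Aiz82], with the Griffiths inequalities.) For $d\ge5$, $\beta<\beta_c$, and the zero-field model with free boundary condition on any finite subset of $\mathbb Z^d$, we have $\sum_j\langle\sigma_i\sigma_j\rangle\le C_d/(\beta_c-\beta)$.*
2. *([Fis67].) For the zero-field model on any finite graph, $\langle\sigma_i\sigma_j\rangle\le\sum_\omega(\tanh\beta)^{|\omega|}$, where the sum runs over self-avoiding paths from $i$ to $j$.*

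We also use the following standard facts; see [BGL14, DS96].

- Variance and entropy tensorize over independent variables.
- For Lipschitz $\Gamma$, we have $\operatorname{var}_\gamma\Gamma\le\mathbb E\|\nabla\Gamma\|^2$. If $\Gamma>0$, then also $\operatorname{ent}_\gamma\Gamma\le\frac12\mathbb E[\|\nabla\Gamma\|^2/\Gamma]$.
- If $\mu\le K\nu$ pointwise, then $\operatorname{var}_\mu\le K\operatorname{var}_\nu$ and $\operatorname{ent}_\mu\le K\operatorname{ent}_\nu$.
- Suppose a continuous-time chain is reversible for $\mu$ and has Dirichlet form $\mathcal E$. If $\operatorname{ent}_\mu f^2\le K\mathcal E(f)$ for all $f$, then the chain mixes in time $O(K\log(2+\log(1/\min\mu)))$.

Finally, if $F$ takes the values $u,v$ with probabilities $p=\psi(y)$ and $q=\bar\psi(y)$, then the two-point inequality gives
$$\operatorname{ent}F^2\le pq\,\frac{\log p-\log q}{p-q}\,(u-v)^2\le2pq\,(1+|y|)\,(u-v)^2. \tag{3.1}$$

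## 4 A conditioning principle for monotone transport maps

**Theorem 6 (Conditioning principle).** *Adopt Assumptions 1 and 2, and let $Z\sim\gamma$. Suppose that $Y:\mathbb R\times\mathbb R^n\to\mathbb R^n$ is $C^1$ and has the following properties.*

*(a) For every $\theta$, every configuration $S$ with spin vector $\sigma$, and every measurable $\Psi\ge0$,*
$$\mathbb E\bigl[\pi_{Y(\theta,Z)}(S)\,\Psi(Y(\theta,Z))\bigr]=\mu_\theta(S)\,\mathbb E\,\Psi(h+\theta\mathbf 1+A\sigma+A^{1/2}Z).$$

*(b) $\|\nabla_zY\|_{\rm op}\le\lambda$ everywhere.*

*(c) $1\le\partial_\theta Y_i\le\kappa$ everywhere, for every $i$.*

*Then, for all $1\le k\le n-1$,*
$$C_{\rm PI}(\mu^k)\lesssim\kappa^2(\lambda^2+1),\qquad C_{\rm LSI}(\mu^k)\lesssim\kappa^2(\lambda^2+\ell_k).$$

We prove this theorem in §4.1 and §4.2. Throughout, sums over $S$ run over sets of size $k$. We abbreviate
$$p_i:=\psi(Y_i(\theta,z)),\qquad q_i:=1-p_i,\qquad \pi:=\pi_{Y(\theta,z)},\qquad Y_i':=\partial_\theta Y_i(\theta,z).$$

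### 4.1 The law of the stopped configuration

By (c), there is a unique $\tau_i$ with $Y_i(\tau_i,Z)=L_i$. Given $Z=z$, the variables $\tau_i$ are independent. The distribution function of $\tau_i$ is $\theta\mapsto p_i$, and its density is $2p_iq_iY_i'$.

Let $S^\star$ index the $k$ smallest of the $\tau_i$, and let $\nu$ be its law. Decomposing according to the $k$-th or the $(k+1)$-st smallest value gives
$$\mathbb P(S^\star=S\mid Z=z)=\int\pi(S)\sum_{i\in S}2q_iY_i'\,d\theta=\int\pi(S)\sum_{j\notin S}2p_jY_j'\,d\theta. \tag{4.1}$$
Let $w(\theta):=\mu_\theta(|S|=k)$, so that $\mu_\theta(S)=w(\theta)\,\mu^k(S)$ when $|S|=k$.

**Lemma 7.** *For all $\theta,i,j$ and all $S$ of size $k$, with expectations over $Z$,*
$$\mathbb E[\pi(S)q_i]\asymp\mu^k(S)\,w\bar\psi,\qquad \mathbb E[\pi(S)p_j]\asymp\mu^k(S)\,w\psi,$$
$$\mathbb E[\pi(S)q_ip_j]\lesssim\mu^k(S)\,w\psi\bar\psi,\qquad \mathbb E[\pi(S)q_ip_j(1+|Y_i|)]\lesssim\mu^k(S)\,w\psi\bar\psi\,(1+|\theta|).$$
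*Here $w$, $\psi$, and $\bar\psi$ are evaluated at $\theta$.*

**Proof.** By (a), we may replace $\pi(S)$ by $\mu_\theta(S)$ and each $Y_i$ by $\theta+\xi_i$, where $\xi:=h+A\sigma+A^{1/2}Z$. Each $\xi_i$ is Gaussian, with mean at most $2M$ in absolute value and variance $a\le M$.

The functions $\log\psi$ and $\log\bar\psi$ are $2$-Lipschitz, and $1+|\theta+\xi_i|\le(1+|\theta|)e^{|\xi_i|}$. The claims now follow from $\mathbb Ee^{-2|\xi_i|}\gtrsim1$ and $\mathbb Ee^{3|\xi_i|+2|\xi_j|}\lesssim1$. ∎

**Lemma 8.** *We have $\mu^k\lesssim\kappa\nu$ pointwise, and*
$$\int w\psi\bar\psi\,d\theta\lesssim\frac1n,\qquad\int w\psi\bar\psi\,(1+|\theta|)\,d\theta\lesssim\frac{\ell_k}n .$$

**Proof.** Let $I_-:=\int w\bar\psi\,d\theta$ and $I_+:=\int w\psi\,d\theta$. The first formula in (4.1), property (c), and Lemma 7 give
$$kI_-\,\mu^k(S)\lesssim\nu(S)\lesssim\kappa\,kI_-\,\mu^k(S).$$
Summing over $S$ yields $\kappa^{-1}\lesssim kI_-\lesssim1$, and hence $\mu^k\lesssim\kappa\nu$. The second formula in (4.1) similarly yields $(n-k)I_+\lesssim1$. Therefore
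$$\int w\psi\bar\psi\,d\theta\le\min\{I_-,I_+\}\lesssim\frac1n.$$

Next let $T:=\log(n/k)$. For $\theta<0$,
$$\psi(\theta)\,(|\theta|-T)_+\le e^{-2|\theta|}(|\theta|-T)_+\le e^{-2T}\le k/n.$$
It follows that
$$\int_{-\infty}^0w\psi\bar\psi\,|\theta|\,d\theta\le T\int w\psi\bar\psi\,d\theta+\frac kn\,I_-\lesssim\frac{T+1}n .$$
The integral over $\theta>0$ is bounded in the same way, with $\log(n/(n-k))$ and $I_+$ in place of $T$ and $I_-$. The two logarithms sum to $\ell_k\ge\log4$. ∎

### 4.2 Transfer of the functional inequalities

For $i\in S$ and $j\notin S$, define
$$r(S,i,j):=2\,\pi(S)\,q_ip_jY_j',$$
which is a function of $(\theta,z)$. Since $\pi(S)q_ip_j=\pi(S^{ij})p_iq_j$, we also have
$$r(S,i,j)=2\,\pi(S^{ij})\,p_iq_jY_j'. \tag{4.2}$$

This quantity has the following meaning. Fix $z$ and $i$, and order the variables $\tau_l$ with $l\ne i$. Consider the event that the $k-1$ smallest are indexed by $S\setminus\{i\}$, that the next one is $\tau_j$, and that $\tau_j\in d\theta$. Its probability is
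$$\frac{\pi(S)}{p_iq_j}\cdot2p_jq_jY_j'\,d\theta=\frac{r(S,i,j)}{p_iq_i}\,d\theta. \tag{4.3}$$
On this event, $S^\star=S$ if $\tau_i<\theta$, which has probability $p_i$. Otherwise $S^\star=S^{ij}$.

Fix a function $f$ on sets of size $k$, not identically zero, and put
$$e_i(\theta,z):=\sum_{S\ni i}\sum_{j\notin S}r(S,i,j)\,(\nabla_{ij}f(S))^2,\qquad e:=\sum_ie_i .$$

**Lemma 9 (Fluctuations given $Z$).** *For every $z$,*
$$\operatorname{var}\bigl(f(S^\star)\mid Z=z\bigr)\le\int e\,d\theta,\qquad \operatorname{ent}\bigl(f(S^\star)^2\mid Z=z\bigr)\le2\int\sum_i(1+|Y_i|)\,e_i\,d\theta .$$

**Proof.** Tensorize over the independent variables $\tau_i$. On the event in (4.3), the variance in $\tau_i$ equals $p_iq_i(\nabla_{ij}f(S))^2$. By (3.1), the entropy in $\tau_i$ is at most $2(1+|Y_i|)$ times this quantity. Integrating against (4.3) proves both bounds. ∎

**Lemma 10 (Dependence on $Z$).** *For a function $\varphi$ on sets of size $k$, let $\Gamma_\varphi(z):=\mathbb E[\varphi(S^\star)\mid Z=z]$. Then $\Gamma_\varphi$ is Lipschitz, and almost everywhere*
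$$\|\nabla\Gamma_f\|^2\le4\lambda^2\int e\,d\theta,\qquad\|\nabla\Gamma_{f^2}\|^2\le16\lambda^2\,\Gamma_{f^2}\int e\,d\theta .$$

**Proof.** To compare $z$ and $z'$, change the laws of $\tau_1,\dots,\tau_n$ one at a time. At step $i$, let $\Theta$ be the $k$-th smallest of the other variables. Let $j$ be its index, and let $R$ index the $k-1$ smaller ones. The change in the expectation at this step is
$$\mathbb E\Bigl[\bigl(p_i(\Theta,z')-p_i(\Theta,z)\bigr)\bigl(\varphi(R\cup\{i\})-\varphi(R\cup\{j\})\bigr)\Bigr],$$
where $\tau_l$ has its law at $z'$ for $l<i$ and its law at $z$ for $l>i$.

By (b), $p_i$ is Lipschitz in $z$, uniformly in $\theta$. Hence $\Gamma_\varphi$ is Lipschitz. The densities of the $\tau_l$ are continuous in $z$, so by Scheffé's lemma these intermediate laws converge in total variation as $z'\to z$. We may therefore pass to the limit in the difference quotients. Using (4.3) and $\nabla_zp_i=2p_iq_i\nabla_zY_i$, we obtain
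$$\nabla\Gamma_\varphi=\int\sum_ic_i\,\nabla_zY_i\,d\theta,\qquad c_i:=2\sum_{S\ni i}\sum_{j\notin S}r(S,i,j)\bigl(\varphi(S)-\varphi(S^{ij})\bigr).$$
By (b),
$$\|\nabla\Gamma_\varphi\|\le\lambda\int\|c\|\,d\theta. \tag{4.4}$$

For $\phi\ge0$, define
$$g^+_\phi:=\sum_S\pi(S)\phi(S)\sum_{j\notin S}2p_jY_j',\qquad g^-_\phi:=\sum_S\pi(S)\phi(S)\sum_{j\in S}2q_jY_j' .$$
By (4.1), both functions integrate in $\theta$ to $\Gamma_\phi$. For each fixed $i$,
$$\sum_{S\ni i}\sum_{j\notin S}r(S,i,j)\,\phi(S)\le g^+_\phi,\qquad\sum_{S\ni i}\sum_{j\notin S}r(S,i,j)\,\phi(S^{ij})\le g^-_\phi. \tag{4.5}$$
The first inequality uses $q_i\le1$. The second uses (4.2), $p_i\le1$, and the injectivity of $(S,j)\mapsto(S^{ij},j)$.

For $\varphi=f$, the Cauchy–Schwarz inequality and (4.5) with $\phi=1$ give $c_i^2\le4g^+_1e_i$. Thus $\|c\|^2\le4g_1^+e$. Applying the Cauchy–Schwarz inequality in $\theta$ to (4.4) proves the first claim.

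For $\varphi=f^2$, we use
$$\bigl(f(S)^2-f(S^{ij})^2\bigr)^2\le2\bigl(f(S)^2+f(S^{ij})^2\bigr)(\nabla_{ij}f(S))^2$$
and the same argument to obtain $\|c\|^2\le8(g^+_{f^2}+g^-_{f^2})\,e$. Hence $(\int\|c\|\,d\theta)^2\le16\,\Gamma_{f^2}\int e\,d\theta$, which proves the second claim. ∎

**Proof of Theorem 6.** Decompose the variance and the entropy by conditioning on $Z$. Lemmas 9 and 10 and the Gaussian inequalities give
$$\operatorname{var}_\nu f\le(1+4\lambda^2)\,\mathbb E\int e\,d\theta,$$
$$\operatorname{ent}_\nu f^2\le2\,\mathbb E\int\sum_i(1+|Y_i|)\,e_i\,d\theta+8\lambda^2\,\mathbb E\int e\,d\theta .$$
Now bound $Y_j'$ by $\kappa$ in the definition of $r$, and apply Lemmas 7 and 8. This yields
$$\mathbb E\int e\,d\theta\lesssim\kappa\,\mathcal D(f),\qquad\mathbb E\int\sum_i(1+|Y_i|)\,e_i\,d\theta\lesssim\kappa\,\ell_k\,\mathcal D(f).$$
Since $\mu^k\lesssim\kappa\nu$, passing from $\nu$ to $\mu^k$ costs one more factor of order $\kappa$. ∎

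### 4.3 Local exchanges

To treat the local dynamics, we use a crude form of the classical moving particle argument.

**Lemma 11.** *For any connected graph $G=([n],E)$,*
$$\mathcal D(f)\lesssim n^4\sum_{\{u,v\}\in E}\mathbb E_{\mu^k}(\nabla_{uv}f)^2 .$$

**Proof.** Fix $i\ne j$ and a self-avoiding path $i=v_0,\dots,v_m=j$. Let $S$ contain $i$ but not $j$. Write $0=b_0<\dots<b_s$ for the indices of the path vertices in $S$, and set $b_{s+1}:=m$.

For $l=s,s-1,\dots,0$, move the plus spin at $v_{b_l}$ along the path to $v_{b_{l+1}}$, one edge at a time. This transforms $S$ into $S^{ij}$ and uses each edge of the path exactly once.

Every intermediate configuration differs from $S$ at no more than four sites. By Assumption 2, its probability is comparable to $\mu^k(S)$. Moreover, $S$ can be recovered from the intermediate configuration, the current edge, and the pair $(b_l,b_{l+1})$. This pair takes at most $m^2$ values. The Cauchy–Schwarz inequality along the path therefore gives
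$$\mathbb E_{\mu^k}\bigl[\mathbf 1_{\{i\in S,\,j\notin S\}}(\nabla_{ij}f)^2\bigr]\lesssim m^3\sum_{\{u,v\}\in E}\mathbb E_{\mu^k}(\nabla_{uv}f)^2 .$$
Use $m\le n$, sum over $(i,j)$, and divide by $n$. ∎

## 5 Reverse heat flow estimates

It remains to construct the family of maps required by Theorem 6.

**Theorem 12 (Monotone Lipschitz transport maps).** *Under Assumption 1, there is a $C^1$ map $Y$ satisfying (a), (b), and (c) with*
$$\lambda=\sqrt{2a}\,\Lambda,\qquad\kappa=1+2a\chi\Lambda .$$

**Proof.** Let $B:=A^{1/2}$. Take $\sigma\sim\mu_\theta$ and an independent $g\sim\gamma$. For $s\in[0,1]$, let $\rho_s$ be the density of
$$W_s:=sB\sigma+g.$$
Then $\rho_0=\gamma$. For $s>0$, the density $\rho_s$ is the Ornstein–Uhlenbeck evolution of $\rho_1$ at time $\log(1/s)$.

We have $\langle\sigma,A\sigma\rangle=\langle\sigma,J\sigma\rangle+an$. By Bayes' rule, the law of $\sigma$ given $W_s=x$ is therefore the Ising measure with interaction $(1-s^2)J$ and field $h+\theta\mathbf 1+sBx$. Let $m_s(y)$ denote the mean of the Ising measure with interaction $(1-s^2)J$ and field $y$.

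Differentiating $\rho_s(x)=\sum_\sigma\mu_\theta(\sigma)\,\gamma(x-sB\sigma)$ gives
$$\partial_s\rho_s+\operatorname{div}\bigl(\rho_s\,B\,m_s(h+\theta\mathbf 1+sBx)\bigr)=0 .$$
The vector field is smooth, bounded, and Lipschitz in $x$. Its flow $x_s(\theta,z)$, started from $x_0=z$, is smooth in $(\theta,z)$ and pushes $\gamma$ forward to $\rho_s$. This is the reverse heat flow.

Put $u_s:=Bx_s$, so that
$$\partial_su_s=A\,m_s(h+\theta\mathbf 1+su_s),\qquad u_0=Bz, \tag{5.1}$$
and define
$$Y(\theta,z):=h+\theta\mathbf 1+u_1(\theta,z).$$

*Property (a).* The vector $Y(\theta,Z)$ has the law of $h+\theta\mathbf 1+BW_1=h+\theta\mathbf 1+A\sigma+Bg$. At $s=1$, the conditional law of $\sigma$ is the product measure with this field. The two sides of (a) compute $\mathbb E[\mathbf 1_{\{\sigma=S\}}\Psi(h+\theta\mathbf 1+BW_1)]$ by conditioning on $W_1$ and on $\sigma$, respectively.

*Property (b).* Let $\Sigma_s$ be the Jacobian of $m_s$ at the point $h+\theta\mathbf 1+su_s$. It is the covariance matrix of an Ising measure with interaction $(1-s^2)J$. By Lemma 4, the matrix $A\Sigma_s$ has non-negative entries. Its row sums and its operator norm are both at most $2a\chi_{1-s^2}$.

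Differentiating (5.1) in $z$ gives
$$\partial_s\nabla_zu_s=sA\Sigma_s\nabla_zu_s,\qquad\nabla_zu_0=B.$$
By Grönwall's inequality and the substitution $t=1-s^2$,
$$\|\nabla_zY\|_{\rm op}\le\sqrt{2a}\,\exp\Bigl(2a\int_0^1s\,\chi_{1-s^2}\,ds\Bigr)=\sqrt{2a}\,\Lambda .$$

*Property (c).* The vector $v_s:=\partial_\theta u_s$ solves
$$\partial_sv_s=A\Sigma_s(\mathbf 1+sv_s),\qquad v_0=0 .$$
All coefficients are non-negative, so $v_s\ge0$ coordinatewise, for instance by Picard iteration. The bound on the row sums gives
$$\|v_s\|_\infty\le2a\chi+\int_0^s2a\,s'\chi_{1-s'^2}\,\|v_{s'}\|_\infty\,ds' .$$
Grönwall's inequality yields $\|v_1\|_\infty\le2a\chi\Lambda$. Since $\partial_\theta Y=\mathbf 1+v_1$, property (c) follows. ∎

We now combine the estimates.

**Proof of Theorem 1.** Theorem 12 gives $\kappa\lesssim\chi\Lambda$ and $\lambda\lesssim\Lambda$. The bounds on $C_{\rm PI}$ and $C_{\rm LSI}$ then follow from Theorem 6.

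By Assumption 2, the acceptance probabilities are bounded below by a constant, and $\log(1/\min\mu^k)\lesssim n$. The Dirichlet form of the global dynamics is comparable to $\frac n{k(n-k)}\mathcal D$. Since $x\log(1/x)\le1$, we have $\frac{k(n-k)}n\ell_k\le n$. The global dynamics thus has log-Sobolev constant $\lesssim n\chi^2\Lambda^4$, which gives the bound on $t_{\rm glob}$.

For the local dynamics, Lemma 11 and $\ell_k\lesssim\log n$ give a log-Sobolev constant $\lesssim\chi^2\Lambda^4n^4\log n$. The bound on $t_{\rm loc}$ follows. ∎

**Proof of Theorems 2 and 3.** Suppose first that, for some $K\ge1$,
$$\chi_t\le\frac K{\max\{1-t,\delta\}}\qquad\text{for all }t\in[0,1]. \tag{5.2}$$
Then $\int_0^1\chi_t\,dt\le K\log(e/\delta)$, and so
$$\chi^2\Lambda^4\le K^2e^{4aK}\,\delta^{-2-4aK}. \tag{5.3}$$
It remains to verify (5.2). Let $\beta_*$ stand for $\beta_c$ or $\beta_u$, and note that
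$$\beta_*-t\beta\ge\beta_*\max\{1-t,\;1-\beta/\beta_*\}. \tag{5.4}$$

On $\mathbb Z^d$, a boundary condition acts as an external field of size at most $2d\beta_c$, and $a\le2d\beta_c$. Thus $M$ depends only on $d$. The first part of Lemma 5, inequality (5.4), and $\chi_t\le n$ give (5.2) with $K$ depending only on $d$. Theorem 2 follows from (5.3) and Theorem 1.

On a graph of maximum degree $\Delta$, put $x:=\tanh(t\beta)\le1/2$. There are at most $\Delta(\Delta-1)^{m-1}$ self-avoiding paths of length $m\ge1$ from a given vertex. When $t\beta<\beta_u$, the second part of Lemma 5 therefore gives
$$\chi_t\le\frac{1+x}{1-(\Delta-1)x}.$$
We have $\tanh'\ge3/4$ on $[0,\beta_u]$ and $(\Delta-1)\beta_u\ge1$. By (5.4),
$$1-(\Delta-1)x\ge\frac34(\Delta-1)(\beta_u-t\beta)\ge\frac34\max\{1-t,\;1-\beta/\beta_u\}.$$
Together with $\chi_t\le n$, this proves (5.2) with $K=2$.

Finally, $a\le\Delta\beta_u\le3\operatorname{artanh}(1/2)<1.7$. Hence $M$ is universal and $2+4aK<16$. Theorem 3 follows from (5.3) and Theorem 1. ∎

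## References

[AG83] M. Aizenman and R. Graham. On the renormalized coupling constant and the susceptibility in $\phi^4_4$ field theory and the Ising model in four dimensions. *Nuclear Phys. B* 225 (1983).

[Aiz82] M. Aizenman. Geometric analysis of $\phi^4$ fields and Ising models. *Comm. Math. Phys.* 86 (1982).

[BB19] R. Bauerschmidt and T. Bodineau. A very simple proof of the LSI for high temperature spin systems. *J. Funct. Anal.* 276 (2019).

[BBD25] R. Bauerschmidt, T. Bodineau, and B. Dagallier. Kawasaki dynamics beyond the uniqueness threshold. *Probab. Theory Related Fields* 192 (2025).

[BD24] R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for near critical Ising models. *Comm. Pure Appl. Math.* 77 (2024).

[BGL14] D. Bakry, I. Gentil, and M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators.* Springer, 2014.

[CCYZ25] X. Chen, Z. Chen, Y. Yin, and X. Zhang. Rapid mixing at the uniqueness threshold. *STOC*, 2025.

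[CDKP22] C. Carlson, E. Davies, A. Kolla, and W. Perkins. Computational thresholds for the fixed-magnetization Ising model. *STOC*, 2022.

[CJMYZ26] X. Chen, Z. Ju, T. Miao, Y. Yin, and X. Zhang. Edge-tilting field dynamics: rapid mixing at the uniqueness threshold and optimal mixing for Swendsen–Wang dynamics. arXiv:2604.10525, 2026.

[CM00] N. Cancrini and F. Martinelli. On the spectral gap of Kawasaki dynamics under a mixing condition revisited. *J. Math. Phys.* 41 (2000).

[CMR02] N. Cancrini, F. Martinelli, and C. Roberto. The logarithmic Sobolev constant of Kawasaki dynamics under a mixing condition revisited. *Ann. Inst. H. Poincaré Probab. Statist.* 38 (2002).

[CNZ24] S. Chewi, A. Nitanda, and M. S. Zhang. Uniform-in-$N$ log-Sobolev inequality for the mean-field Langevin dynamics with convex energy. arXiv preprint, 2024.

[DS96] P. Diaconis and L. Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. *Ann. Appl. Probab.* 6 (1996).

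[DSS23] J. Ding, J. Song, and R. Sun. A new correlation inequality for Ising models with external fields. *Probab. Theory Related Fields* 186 (2023).

[Fis67] M. E. Fisher. Critical temperatures of anisotropic Ising lattices. II. General upper bounds. *Phys. Rev.* 162 (1967).

[FKG71] C. M. Fortuin, P. W. Kasteleyn, and J. Ginibre. Correlation inequalities on some partially ordered sets. *Comm. Math. Phys.* 22 (1971).

[KM12] Y.-H. Kim and E. Milman. A generalization of Caffarelli's contraction theorem via (reverse) heat flow. *Math. Ann.* 354 (2012).

[KPPY24] A. Kuchukova, M. Pappik, W. Perkins, and C. Yap. Fast and slow mixing of the Kawasaki dynamics on bounded-degree graphs. *APPROX/RANDOM*, 2024.

[LS12] E. Lubetzky and A. Sly. Critical Ising on the square lattice mixes in polynomial time. *Comm. Math. Phys.* 313 (2012).

[LuY93] S. L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. *Comm. Math. Phys.* 156 (1993).

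[LY98] T.-Y. Lee and H.-T. Yau. Logarithmic Sobolev inequality for some models of random walks. *Ann. Probab.* 26 (1998).

[MS23] D. Mikulincer and Y. Shenfeld. On the Lipschitz properties of transportation along heat flows. In *Geometric Aspects of Functional Analysis*, Springer, 2023.

[Ros97] B. Rosén. On sampling with probability proportional to size. *J. Statist. Plann. Inference* 62 (1997).

[She24] Y. Shenfeld. Exact renormalization groups and transportation of measures. *Ann. Henri Poincaré* 25 (2024).

[Yau96] H.-T. Yau. Logarithmic Sobolev inequality for lattice gases with mixing conditions. *Comm. Math. Phys.* 181 (1996).
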